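# K-stability of general polarisations: an exact criterion in Dervan's range and an optimal one beyond it

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We work over $\mathbb C$. Throughout, $(X,\Delta)$ is a projective klt pair of dimension $n\ge2$ and $L$ is an ample $\mathbb Q$-line bundle. Put
$$K=K_X+\Delta,\qquad V=L^n,\qquad \mu=-K\cdot L^{n-1}/V.$$
We omit pullbacks. For a prime divisor $F$ over $X$, let $A(F)$ be its log discrepancy and $T(F)$ its pseudoeffective threshold with respect to $L$. Set
$$S(F)=S_L(F)=\frac1V\int_0^\infty\operatorname{vol}(L-tF)\,dt,\qquad \beta(F)=A(F)+\frac{d}{dt}\Big|_{t=0}S_{L+tK}(F).$$
Thus $\beta$ is the invariant of Dervan–Legendre [DL]. The alpha and delta invariants are $\alpha=\inf A/T>0$ and $\delta=\inf A/S\ge\frac{n+1}n\alpha$ [BlJ].

### Previous results

Dervan [D1] proved K-stability under the two conditions
$$\text{(i)}\ \ \alpha>\tfrac n{n+1}\mu,\qquad\qquad\text{(ii)}\ \ -K-\tfrac n{n+1}\mu L\ \text{ is nef}.$$
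He later obtained uniform K-stability and, for manifolds, coercivity of the Mabuchi functional [D2].

K. Zhang [Zh], improving Li–Shi–Yao [LSY], proved that a manifold has a constant scalar curvature Kähler (cscK) metric in $c_1(L)$ if $K_X+\delta L$ is ample and $\delta>n\mu-(n-1)s$. Here $s$ is the nef threshold, the largest number with $-K_X-sL$ nef. Refinements through J-stability [GC, Ha] use intersection numbers on all subvarieties, and also assume positivity of $K_X+\delta L$. All these conditions are only sufficient.

The known exact criteria for a cscK metric strengthen K-polystability, either to a completed notion [BJ3, DZ] or to a uniform one [Tr]. J. Liu [Liu] disproved the original Yau–Tian–Donaldson conjecture, which asks for K-polystability alone.

For $L=-K$, single divisors detect stability (Fujita, Li, building on Li–Xu), and K-stability implies uniform K-stability [LXZ]. Following Delcroix's results on certain spherical varieties, Dervan and Legendre [DL, §1] suggested that test configurations with irreducible central fibre might suffice whenever $L$ is close to $-K_X$.

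### New results

We first keep (ii) and replace (i) by a necessary and sufficient condition. Divisorial stability is recalled in §2. It implies uniform K-stability and, when $X$ is smooth and $\Delta=0$, the existence of a cscK metric [BJ2, Li].

**Theorem A.**

(a) *Assume (ii). Then $(X,\Delta;L)$ is divisorially stable if and only if there is $\varepsilon>0$ with $\beta(F)\ge\varepsilon S(F)$ for all $F$.*

*In (b) and (c), assume that $-K-\frac n{n+1}\mu L$ is ample.*

(b) *K-semistability is equivalent to $\beta(F)\ge0$ for all $F$. Each of K-stability, uniform K-stability and divisorial stability is equivalent to $\beta(F)>0$ for all $F$. K-semistability, K-stability and K-polystability can all be tested on test configurations with integral central fibre.*

(c) *If $X$ is smooth and $\Delta=0$, then $c_1(L)$ contains a cscK metric if and only if $(X,L)$ is K-polystable.*

So on every Fano manifold, the Dervan–Legendre suggestion and the original Yau–Tian–Donaldson conjecture hold on an explicit open cone of polarisations containing $-K_X$.

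Next we drop (ii).

**Theorem B.** *Let $s\in\mathbb R$ be such that $-K-sL$ is nef, and put $\nu=n(\mu-s)\ge0$. Then $(X,\Delta;L)$ is divisorially stable if*
$$\Lambda:=\delta+\max\{2\alpha-\delta,0\}\cdot\min\{1,\nu/\alpha\}\ >\ n\mu-(n-1)s.\tag{1}$$
*In particular, each of the following conditions suffices:*
$$\delta>n\mu-(n-1)s,\tag{2}$$
$$\alpha>\max\Big\{\frac n{n+1}\mu,\ \frac{n\mu-(n-1)s}2\Big\}.\tag{3}$$

Dervan's theorem is the case $s=\frac n{n+1}\mu$ of (3). Condition (2) is Zhang's criterion without its ampleness hypothesis. For pairs, the bound (1) cannot be improved.

**Theorem C.** *Take rational numbers $s_0<\mu_0$ and real numbers $\alpha_0>0$, $\delta_0\ge\frac{n+1}n\alpha_0$ that satisfy the strict reverse of (1). Then there is a log smooth klt polarised pair of dimension $n$ with slope $\mu_0$, nef threshold $s_0$, $\alpha\ge\alpha_0$ and $\delta\ge\delta_0$ that is not K-semistable.*

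Dervan's example was $L_\lambda=3H-\sum_{i\le7}E_i-\lambda E_8$ on a general del Pezzo surface of degree one. This class is ample exactly for $0<\lambda<4/3$. He proved K-stability for $\frac{10-\sqrt{10}}9<\lambda<\sqrt{10}-2$, and [HW, CM] removed the generality assumption.

**Theorem D.** *On every smooth del Pezzo surface of degree one, $L_\lambda$ is uniformly K-stable and admits a cscK metric for every rational $\lambda\in(0,4/3)$.*

## 2. Results used

**Volumes** [BFJ]. On the big cone of a smooth projective variety, $\operatorname{vol}$ is $C^1$ with differential $n\langle\xi^{n-1}\rangle$. For $N$ nef, $\langle\xi^{n-1}\rangle\cdot N$ is increasing in $\xi$ for the pseudoeffective order. For a prime divisor $Z$, the number $\langle\xi^{n-1}\rangle\cdot Z\ge 0$ is the restricted volume of $\xi$ on $Z$. There are nef classes $M$ on higher models, with $\xi-M$ pseudoeffective, along which $M^n\to\operatorname{vol}\xi$ and $M^{n-1}\cdot\theta\to\langle\xi^{n-1}\rangle\cdot\theta$ for every class $\theta$. These are the Fujita approximations.

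**Divisorial stability** [BJ1, BJ2]. We extend $A,S,T,\beta$ homogeneously to the divisorial valuations $r\operatorname{ord}_F$, $r\in\mathbb Q_{\ge0}$. Put $\mathcal R_m=H^0(X,mL)$, always with $m$ sufficiently divisible.

A continuous function $\varphi$ on the Berkovich space $X^{\rm an}$ defines the filtration $\{f\in\mathcal R_m: v(f)+m\varphi(v)\ge\lambda\text{ for all }v\}$. Let $\operatorname{vol}_L(\varphi)$ be its volume, the limit of its normalised mean jumping numbers. The energy of a probability measure $\eta$ is
$$\|\eta\|=\|\eta\|_L=\sup_\varphi\Big(\operatorname{vol}_L(\varphi)-\int\varphi\,d\eta\Big).$$
A Dirac mass $[v]$ has energy $S(v)$. This extends $S$ to a lower semicontinuous function on $X^{\rm an}$.

A *divisorial measure* is a finite convex combination of Dirac masses at divisorial valuations. Its energy is a $C^1$ function of $L$, homogeneous of degree one. Write $\nabla_\theta$ for the derivative in the direction $\theta$, and set
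$$\beta(\eta)=\int A\,d\eta+\nabla_K\|\eta\|.$$
*Divisorial stability* means that $\beta\ge\varepsilon\|\cdot\|$ on divisorial measures for some $\varepsilon>0$.

A normal ample test configuration has a divisorial Monge–Ampère measure $\eta$, with one atom for each component of the central fibre. Its minimum norm is $\|\eta\|$. Its Donaldson–Futaki invariant satisfies $\mathrm{DF}\ge\beta(\eta)$, with equality exactly when the central fibre is reduced [BHJ, BJ2].

A divisor $F$ is *dreamy* if $\bigoplus_{m,j}H^0(mL-jF)$ is finitely generated. It then defines a nontrivial normal test configuration with integral central fibre and $\mathrm{DF}=\beta(F)$ [DL, BJ2].

**Variational principle** [BJ1]. Let $\varphi$ lie in the space $\mathcal E^1$ of non-Archimedean potentials with finite Monge–Ampère energy $\mathrm E(\varphi)$. Then $\|\eta\|\ge\mathrm E(\varphi)-\int\varphi\,d\eta$. If $\|\eta\|<\infty$, equality holds exactly when $\eta=\mathrm{MA}(\varphi)$. Consequently,
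$$\eta=\mathrm{MA}(\varphi)\ \text{ and }\ \int S\,d\eta\le\|\eta\|\quad\Longrightarrow\quad\eta\text{ is a Dirac mass}.\tag{4}$$
Indeed, the inequality $S(v)\ge\mathrm E(\varphi)-\varphi(v)$ must then be an equality for $\eta$-almost every $v$, and for such $v$ we get $\mathrm{MA}(\varphi)=[v]$.

## 3. From measures to single valuations

The first lemma is an algebraic form of a classical inequality of Bonnesen. It is a geometric counterpart of H. Chen's relative isoperimetric inequality [HC]. See [JL] for a related use of Okounkov bodies.

**Lemma 1.** *Let $P,M,N$ be nef classes on a smooth projective $n$-fold. Put $p=N\cdot P^{n-1}$ and $q=N\cdot M^{n-1}$. If $p>0$ and $q\le p$, then*
$$nP\cdot M^{n-1}\ge\frac qpP^n+(n-1)M^n.$$

*Proof.* Put $d=n-1$. By continuity it suffices to prove, for arbitrary ample rational classes, that
$$nP\cdot M^d\ge(q/p)P^n+d\,(p/q)^{1/d}M^n.\tag{5}$$
After scaling, $N$ is a smooth very ample divisor. Take a flag beginning with $N$. For $B$ ample, the Okounkov body $O(B)\subset\mathbb R^n$ has volume $B^n/n!$, and its slice $x_1=0$ has volume $N\cdot B^d/d!$. Also $O(B)+O(B')\subset O(B+B')$ [LM].

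The slice $x_1=0$ is the largest slice. To see this, take a section and replace each factor equal to the equation of $N$ by a section of $\mathcal O(N)$ that does not vanish at the point of the flag. This shows that $(x_1,x')\mapsto(0,x')$ maps $O(B)$ into itself.

Now let $C_1,C_2$ be convex bodies whose slice volumes $f_1,f_2$ have maxima $a_1,a_2$. Let $f$ be the slice volume of $C_1+C_2$, and put $a=(a_1^{1/d}+a_2^{1/d})^d$. By Brunn–Minkowski,
$$\{f\ge ua\}\supset\{f_1\ge ua_1\}+\{f_2\ge ua_2\}\qquad(0<u<1).$$
Integrating the lengths of these intervals over $u$ gives Bonnesen's inequality $|C_1+C_2|\ge a(|C_1|/a_1+|C_2|/a_2)$. For $O(M)$ and $\varepsilon O(P)$ it yields
$$(M+\varepsilon P)^n\ge(q^{1/d}+\varepsilon p^{1/d})^d\,(M^n/q+\varepsilon P^n/p).$$
The two sides agree at $\varepsilon=0$. Comparing their derivatives there gives (5). ∎

Write $-K=sL+N$ with $N$ nef. Then $\nu=n(\mu-s)=nN\cdot L^{n-1}/V$. Define
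$$R(F)=\frac1{N\cdot L^{n-1}}\int_0^{T(F)}\langle(L-tF)^{n-1}\rangle\cdot N\,dt\ \le\ T(F),$$
and extend $R$ homogeneously. If $N\equiv0$, put $R=0$.

**Proposition 2.** *For every divisorial measure $\eta$ there is a number $\rho$ such that*
$$\beta(\eta)=\int A\,d\eta-(s-\nu)\|\eta\|-\nu\rho,\tag{6}$$
$$\|\eta\|\le\int S\,d\eta,\qquad\rho\le\int R\,d\eta,\qquad\rho\le2\|\eta\|.\tag{7}$$
*For $\eta=[v]$ one has $\rho=R(v)$. In particular $\beta=A-(s-\nu)S-\nu R$ and $R\le2S$ on divisorial valuations.*

*Proof.* Write $\eta=\sum m_i[v_i]$ with $m_i>0$ and distinct $v_i=r_i\operatorname{ord}_{F_i}$, where the $F_i$ lie on one smooth model. For a real vector $c=(c_i)$, let $e_L(c)$ be the volume of the filtration whose order function on $\mathcal R_m$ is $\chi(f)=\min_i(v_i(f)+mc_i)$.

*Step 1. We have $\|\eta\|_L=\max_c\,(e_L(c)-\sum m_ic_i)$.* This is implicit in [BJ2]. Given a continuous $\varphi$, the choice $c_i=\varphi(v_i)$ gives $\operatorname{vol}_L(\varphi)\le e_L(c)$.

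Conversely, given $c$, take a basis $(f_j)$ of $\mathcal R_m$ compatible with $\chi$, and put $\varphi_m(v)=\frac1m\max_j(\chi(f_j)-v(f_j))$. Then $\varphi_m(v_i)\le c_i$. The filtration of $\varphi_m$ contains the one generated by $\chi|_{\mathcal R_m}$, whose volume tends to $e_L(c)$ [BC].

The expression to be maximised is continuous and is unchanged by adding a constant to all $c_i$. On $\{\min c_i=0\}$ the function $e_L$ is bounded and $\sum m_ic_i$ is proper. So the maximum is attained.

*Step 2. Differentiation.* Fix a maximiser $c$ with $\min c_i=0$, and put $\bar c=\sum m_ic_i$. Let $\lambda_0=c_i$ if some $v_i$ is trivial, and $\lambda_0=\infty$ otherwise. Let $D_\lambda$ be the coefficientwise maximum of $0$ and the divisors $r_i^{-1}(\lambda-c_i)F_i$ with $r_i>0$. For every ample $L'$,
$$e_{L'}(c)=\frac1{(L')^n}\int_0^{\lambda_0}\operatorname{vol}(L'-D_\lambda)\,d\lambda.$$

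The divisor $D_\lambda$ is convex in $\lambda$ and $D_0=0$. So if $L-D_{\lambda'}$ is pseudoeffective, then $L-D_\lambda$ is big for $0\le\lambda<\lambda'$. Hence there is $\tau\le\lambda_0$ such that $L-D_\lambda$ is big on $(0,\tau)$ and not pseudoeffective on $(\tau,\lambda_0)$. Since volume is locally Lipschitz, we may differentiate under the integral at $L'=L$.

The difference $\|\eta\|_{L'}-e_{L'}(c)$ is minimal at $L'=L$, so its two terms have the same derivative there. On $(0,\tau)$ put
$$x=\frac{\operatorname{vol}(L-D_\lambda)}V,\quad y=\frac{\langle(L-D_\lambda)^{n-1}\rangle\cdot L}V,\quad z=\frac{\langle(L-D_\lambda)^{n-1}\rangle\cdot N}{N\cdot L^{n-1}},$$
with $z=0$ if $N\equiv0$. We obtain
$$\|\eta\|=\int_0^\tau x-\bar c,\qquad\|\eta\|=\nabla_L\|\eta\|=n\int_0^\tau(y-x),\qquad\nabla_N\|\eta\|=\nu\int_0^\tau(z-x).$$
Set $\rho=\int_0^\tau z-\bar c$. Then $\nabla_N\|\eta\|=\nu(\rho-\|\eta\|)$, which gives (6).

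*Step 3. The estimates.* We have $x,z\le1$. If $v_i$ is trivial, then $\tau\le c_i$. Otherwise $D_\lambda\ge r_i^{-1}(\lambda-c_i)F_i$. Splitting the integrals at $c_i$ and using monotonicity gives, in both cases,
$$\int_0^\tau x\le c_i+S(v_i),\qquad\int_0^\tau z\le c_i+R(v_i).$$
Averaging with weights $m_i$ proves the first two inequalities in (7).

Finally, apply Lemma 1 with $P=L$ and with $M$ running through Fujita approximations of $L-D_\lambda$. Here $q\le p$ because $L-M$ is pseudoeffective. In the limit, $ny\ge z+(n-1)x$. Hence $\rho-\|\eta\|=\int(z-x)\le n\int(y-x)=\|\eta\|$. ∎

**Proof of Theorem A(a).** By (6) and (7),
$$\beta(\eta)\ge\int\beta\,d\eta+(s-\nu)\Big(\int S\,d\eta-\|\eta\|\Big).\tag{8}$$
Under (ii) we may take $s=\frac n{n+1}\mu$, and then $\nu=s$. So for any $\varepsilon\ge0$, the inequality $\beta\ge\varepsilon S$ on divisors gives $\beta(\eta)\ge\varepsilon\int S\,d\eta\ge\varepsilon\|\eta\|$. The converse follows by taking Dirac masses. ∎

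**Corollary 3.** *Suppose that $A\ge aS+bR$ on all divisors, where $a\ge0$ and $0\le b\le\nu$. Then $\beta(\eta)\ge(a+2b-s-\nu)\|\eta\|$ for every divisorial measure $\eta$.*

*Proof.* By (7), $\int A\,d\eta\ge a\|\eta\|+b\rho$. Thus $\beta(\eta)\ge(a-s+\nu)\|\eta\|-(\nu-b)\rho$. Now use $\rho\le2\|\eta\|$. ∎

**Proof of Theorem B.** Note that $s+\nu=n\mu-(n-1)s$. Take $b=0$ if $\delta\ge2\alpha$, and $b=\min\{\alpha,\nu\}$ otherwise. Put $a=\delta(1-b/\alpha)$. Then $aS+bR\le(a/\delta+b/\alpha)A=A$ and $a+2b=\Lambda$. So Corollary 3 shows that (1) implies divisorial stability.

Clearly (2) implies (1). Assume (3). If $\nu\ge\alpha$, then $\Lambda\ge2\alpha>s+\nu$. If $\nu<\alpha$, then
$$\Lambda\ge\delta(1-\nu/\alpha)+2\nu\ge\tfrac{n+1}n(\alpha-\nu)+2\nu>\mu+\tfrac{n-1}n\nu=s+\nu.\qquad∎$$

## 4. A divisor attaining the threshold

In §§4–5 we assume that $-K-\frac n{n+1}\mu L$ is ample. Fix a rational $s>\frac n{n+1}\mu$ such that $N=-K-sL$ is ample. Then $0<\nu<s$, and $(X,\Delta)$ is log Fano. Put
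$$\Psi=(s-\nu)S+\nu R=A-\beta,\qquad\kappa=\inf_F\frac{A(F)}{\Psi(F)}\ge\frac\alpha s>0.$$

We show that if $\kappa\le1$, then a dreamy divisor attains it. We follow the strategy of [BLX, LXZ] for $L=-K$. The new term $R$ is handled by sections that restrict to a basis on a divisor proportional to $N$.

Let $Z$ be a general, hence normal and irreducible, member of a very ample multiple of $N$. Take $m$ so divisible that $\mathcal R_m\to H^0(Z,mL)$ is onto. An *$m$-divisor* is a divisor
$$D=\frac{s-\nu}{mh}\sum_{j=1}^h\operatorname{div}f_j+\frac\nu{mh'}\sum_{j=1}^{h'}\operatorname{div}g_j\ \sim_{\mathbb Q}\ sL,$$
where $(f_j)$ is a basis of $\mathcal R_m$ and the $g_j\in\mathcal R_m$ restrict to a basis of $H^0(Z,mL)$.

For a quasi-monomial valuation $w$, let $\Psi^Z_m(w)$ be the maximum of $w(D)$ over all $m$-divisors. It equals $(s-\nu)S_m(w)+\nu S_m^Z(w)$. Here $S_m$ and $S^Z_m$ are the normalised mean jumping numbers of the filtration of $\mathcal R_m$ by $w$ and of its image in $H^0(Z,mL)$.

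By [BlJ, §2, Corollary 2.10], these numbers have limits $S$ and $S^Z$. Moreover $S_m\le(1+\varepsilon_m)S$ and $S_m^Z\le(1+\varepsilon_m)S^Z$, where $0<\varepsilon_m\to0$ independently of $w$. Put $\Psi^Z=\lim\Psi^Z_m$.

**Lemma 4.** *Let $w$ be divisorial. Every $m$-divisor $D$ satisfies $w(D)\le(1+\varepsilon_m)\Psi(w)$. If $Z$ does not contain the centre of $w$, then $\Psi^Z(w)=\Psi(w)$.*

*Proof.* Let $w=\operatorname{ord}_F$ with $F$ on a smooth model $\pi:Y\to X$, and let $\tilde Z$ be the strict transform of $Z$. If $F=\tilde Z$, then $S^Z(w)=0$. Otherwise the image filtration consists of restricted linear series, so
$$S^Z(w)=\frac1{Z\cdot L^{n-1}}\int_0^{T(F)}\langle(L-tF)^{n-1}\rangle\cdot\tilde Z\,dt.$$
This is at most $R(w)$, because $G=\pi^*Z-\tilde Z$ is effective.

If $Z$ does not contain the centre of $w$, then $F$ is not a component of the exceptional divisor $G$. Adding positive multiples of $G$ to $L-tF$ then does not change the volume. So $\langle(L-tF)^{n-1}\rangle\cdot G=0$ and $S^Z(w)=R(w)$. ∎

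An *$\ell$-complement* of $(X,B)$ is a divisor $B^+\ge B$ with $(X,B^+)$ lc and $\ell(K_X+B^+)\sim0$. A *complement* is an $\ell$-complement for some $\ell$. The next lemma is an argument from [BLX].

**Lemma 5.** *Given an effective $\mathbb Q$-divisor $B_0$ on $X$, there is an integer $\ell$ with the following property. Suppose that $(X,B)$ is a klt log Fano pair with $B\ge B_0$, and that $A_{X,B}(F_j)\le\frac1{\ell+1}$ for $j=1,\dots,k$. Then the $F_j$ are dreamy, and they are lc places of a single $\ell$-complement $B^+\ge B_0$.*

*Proof.* By Birkar's theorem ([Bi, Theorem 1.7], in the form of [BLX, Theorem 2.8]), there is $\ell$ with the following property. A pair on an $n$-dimensional variety of Fano type that has a complement has an $\ell$-complement, provided each of its coefficients is a coefficient of $B_0$ or has the form $1-1/i$ with $i\in\mathbb Z_{>0}$.

By [BCHM], there is a $\mathbb Q$-factorial model $W\to X$ extracting exactly the exceptional $F_j$. The crepant pullback $B_W$ of $B$ is effective, so $W$ is of Fano type and $(W,B_W)$ has a complement. In particular $W$ is a Mori dream space, so the $F_j$ are dreamy.

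Let $B'\le B_W$ have coefficient $1-\frac1{\ell+1}$ along each $F_j$ and agree with $B_0$ elsewhere. An $\ell$-complement of $(W,B')$ has coefficients in $\frac1\ell\mathbb Z$, so it has coefficient one along each $F_j$. Push it forward to $X$. ∎

By a *cone* we mean the cone $\mathbb R^r_{\ge0}$ of monomial valuations at a stratum of a log smooth model of $(X,\Delta)$. On a cone, $A$ is linear, and $w\mapsto w(D)$ is increasing and concave for effective $D$. As $D$ ranges over a fixed linear system, only finitely many functions $w\mapsto w(D)$ occur, and they are piecewise linear with integer coefficients [BLX, Lemma 2.5].

**Lemma 6.** *If $\kappa\le1$, then some cone contains rational points $v_i\to v$ with $A(v)=1$ and $A(v_i)/\Psi(v_i)\to\kappa$.*

*Proof.* Let $\varepsilon>0$ be small. Choose $F$ with $A(F)/\Psi(F)<\kappa+\varepsilon$, and choose $Z$ not containing its centre. By Lemma 4, for large $m$ some $m$-divisor $D$ has $t=\operatorname{lct}(X,\Delta;D)<\kappa+\varepsilon$. A divisor $F'$ computing this threshold satisfies $A(F')/\Psi(F')\le t(1+\varepsilon_m)$.

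The class $-K-tD\equiv N+(1-t)sL$ is ample. Apply Lemma 5 with $B_0=\Delta$ and $B=\Delta+t'D$, where $t'$ is rational and slightly smaller than $t$. We conclude that $A/\Psi$ has a minimising sequence consisting of lc places of $\ell$-complements, with $\ell$ fixed.

These complements form a bounded family. Stratify it, make finite étale base changes, and pass to a subsequence. The complements in our sequence are then fibres $\Delta_b^+$ of one family over a smooth connected base. This family has a fibrewise log resolution $\mathcal Y$ whose strata are smooth over the base with irreducible fibres [BLX, §2]. Hence the cones of lc places of the different fibres are identified. After blowing up strata, any rational ray corresponds to a smooth family of divisors $F_b\subset Y_b$.

We claim that $A(F_b)$ and $\Psi(F_b)$ do not depend on $b$. This is clear for $A(F_b)=\operatorname{ord}_{F_b}(\Delta_b^+-\Delta)$.

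Write the crepant pullback of $\Delta_b^+$ as $\Theta_b-\Theta_b'$, with both parts effective and without common components. Then $F_b$ has coefficient one in $\Theta_b$, and $\Theta_b'$ is exceptional. Take an ample $\mathbb Q$-divisor $L'$, a rational $t>0$, a small rational $u>0$, and a general $H\sim_{\mathbb Q}uL'$ with small coefficients. Then
$$u^n\operatorname{vol}(L'-tF_b)=\operatorname{vol}(K_{Y_b}+\Theta_b-utF_b+H).$$
Given two points of the base, we can choose $H$ so that the pairs on the right form a log smooth lc family over an open set containing both. Log canonical volumes are constant in such families [HMX, Theorem 1.8(3)]. So $S_{L'}(F_b)$ is independent of $b$ for all $L'$. The same then holds for its derivative $\Psi(F_b)=\nabla_{-K}S(F_b)$.

We may therefore move the whole minimising sequence to one fibre, which has finitely many cones. Normalise by $A=1$ and take a convergent subsequence. ∎

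**Proposition 7.** *Let $\kappa\le1$, and let $v_i\to v$ be any sequence as in Lemma 6. There is an effective $\mathbb R$-Cartier divisor $D$ such that $(X,\Delta+\kappa D)$ is lc and has $v$ as an lc place. This pair has divisorial lc places, and each such place $F$ is dreamy and satisfies $A(F)=\kappa\Psi(F)$.*

*Proof.* Choose $Z$ containing none of the finitely many centres of the valuations in the cone.

*Step 1. We have $\Psi^Z(v)=1/\kappa$.* By Lemma 4, it suffices to show that the functions $w\mapsto w(G)$, for effective $G\sim_{\mathbb Q}L$, are equicontinuous on bounded subsets of the cone.

Let $Y$ be the smooth model carrying the cone, and let $\mathcal J$ be the multiplier ideal of $kG$ on $Y$, with $k$ divisible. The definition of $\mathcal J$ and subadditivity give
$$kw(G)-A_Y(w)\le w(\mathcal J)\le kw(G).$$
By Nadel vanishing and Castelnuovo–Mumford regularity, $\mathcal J\otimes\mathcal O(kL+P)$ is globally generated for a fixed line bundle $P$. So for each $k$ only finitely many functions $w\mapsto w(\mathcal J)$ occur. Our family therefore lies within $O(1/k)$ of a finite set of continuous functions, for every such $k$. Hence it is equicontinuous.

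*Step 2. For each nonzero effective Cartier divisor $G$, there are $\sigma>0$ and a complement $\Delta+\Gamma$ with $\Gamma\ge\sigma G$ that has $v$ as an lc place.*

Any two filtrations of a vector space have a common compatible basis [AZ, Lemma 3.1]. So we can choose $m$-divisors $D_m$ with $v(D_m)=\Psi_m^Z(v)$ whose basis $(f_j)$ is also compatible with the subspaces $H^0(mL-iG)$. Then $D_m\ge\sigma_mG$, where
$$\sigma_m\to\frac{s-\nu}V\int_0^\infty\operatorname{vol}(L-tG)\,dt>0.$$

Choose rational $t_m<\kappa/(1+\varepsilon_m)$ tending to $\kappa$, and put $B_m=\Delta+t_mD_m$. The pair $(X,B_m)$ is klt by Lemma 4, and it is log Fano since $t_m<1$. For large $m$ we have $B_m\ge\Delta+\sigma G$ with a fixed rational $\sigma>0$. By Step 1, $A_{X,B_m}(v)\to0$. Let $\ell$ be given by Lemma 5 for $B_0=\Delta+\sigma G$.

Work in the face whose interior contains $v$, and let $c>0$ be the least coordinate of $v$. For any $\varepsilon>0$, Diophantine approximation [LX, Lemma 2.7] gives finitely many nonzero integral points $w_j$ and numbers $q_j>0$ such that $|w_j-q_jv|_\infty<c\varepsilon$ and $v$ lies in the convex cone spanned by the $w_j$. Coordinatewise, $(q_j-\varepsilon)v\le w_j\le(q_j+\varepsilon)v$. Since $t_mv(D_m)\le A(v)=1$, we get
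$$A_{X,B_m}(w_j)\le q_jA_{X,B_m}(v)+2\varepsilon.$$
Take $2\varepsilon<\frac1{\ell+1}$, and then take $m$ large. Each $w_j$ is a positive integer multiple of some $\operatorname{ord}_{F_j}$. So Lemma 5 gives a complement $\Delta+\Gamma\ge\Delta+\sigma G$ having every $w_j$ as an lc place. Its log discrepancy is convex, homogeneous and nonnegative on the cone, so it vanishes at $v$.

*Step 3. The ring $\operatorname{gr}_v\bigoplus_m\mathcal R_m$ is finitely generated.*

We use [LXZ, Theorem 4.2], which says the following. Let $(X,\Delta')$ be log Fano, and let $v$ be monomial on a log smooth model $(Y',E')$ of it. Suppose that $v$ is an lc place of a complement $\Delta'+\Gamma'$. Suppose also that the strict transform of $\Gamma'$ dominates an effective ample $\mathbb Q$-divisor containing no stratum of $E'$. Then the associated graded ring of $v$ on the anticanonical ring of $(X,\Delta')$ is finitely generated.

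Choose a nonzero effective $G_0\sim_{\mathbb Q}kL+K$ with $k\gg0$. Let $\Gamma_0$ be given by Step 2 for a multiple of $G_0$. For small rational $u>0$, the divisor
$$\Delta'=\Delta+(1-u)\Gamma_0-uG_0$$
is effective, $(X,\Delta')$ is klt, and $-K_X-\Delta'\sim_{\mathbb Q}ukL$.

Take a log smooth model $(Y',E')$ of $(X,\Delta')$ on which $v$ is monomial. Let $G$ be an effective Cartier divisor on $X$ containing the image of a general very ample divisor of $Y'$. Let $\Gamma$ be given by Step 2 for $G$, and put $\Gamma'=u(G_0+\Gamma)$. Then
$$\Delta'+\Gamma'=\Delta+(1-u)\Gamma_0+u\Gamma$$
is a complement with $v$ as an lc place. So the theorem applies.

*Step 4. Construction of $D$.* Choose homogeneous sections $p_1,\dots,p_e$ whose initial forms generate the graded ring. Then every subspace $\{v\ge\lambda\}\subset\mathcal R_m$ is spanned by monomials in the $p_j$, and so is its image in $H^0(Z,mL)$. Hence $\Psi_m^Z(v)$ is attained by an $m$-divisor all of whose sections are monomials.

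This $m$-divisor has the form $\sum_jc_{j,m}\operatorname{div}p_j$ with $c_{j,m}\ge0$. The coefficients are bounded, because its class is $sL$. Let $D\equiv sL$ be a subsequential limit. By Step 1 and Lemma 4,
$$v(D)=1/\kappa,\qquad w(D)\le\Psi(w)\le A(w)/\kappa\quad\text{for all divisorial }w.$$
So $(X,\Delta+\kappa D)$ is lc with $v$ as an lc place. It is therefore not klt, and it has a divisorial lc place. For any such place $F$, both inequalities above are equalities, so $A(F)=\kappa\Psi(F)$.

Finally, decrease the nonzero coefficients of the $\operatorname{div}p_j$ in $\kappa D$ slightly to rational values. This gives klt log Fano pairs for which $F$ has arbitrarily small log discrepancy. By Lemma 5, $F$ is dreamy. ∎

## 5. Proof of Theorem A(b) and (c)

**Part (b).** If $\kappa\ge1$, then $\beta\ge(\kappa-1)(s-\nu)S$ on divisors. By (8), the same bound holds for divisorial measures. So we have K-semistability, and divisorial stability if $\kappa>1$.

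If $\kappa\le1$, Lemma 6 and Proposition 7 give a nontrivial test configuration with integral central fibre and $\mathrm{DF}=\beta(F)=(\kappa-1)\Psi(F)$.

Hence each semistability condition in (b) is equivalent to $\kappa\ge1$, and each stability condition is equivalent to $\kappa>1$.

Now assume K-polystability with respect to test configurations with integral central fibre. Then $\kappa\ge1$. A normal test configuration with $\mathrm{DF}=0$ therefore has reduced central fibre and $\beta(\eta)=0$. Since $s>\nu$, (8) and (4) show that $\eta$ is a Dirac mass. So the central fibre is integral, and the test configuration is a product. ∎

**Part (c).** A cscK metric implies K-polystability [BDL]. For the converse we use [BJ3, Theorem A]. It says that a cscK metric exists if $\beta(\mathrm{MA}(\varphi))\ge0$ for all $\varphi\in\mathcal E^1$, with equality only for real product configurations. Up to constants, these are the potentials with Monge–Ampère measure $[v_\zeta]$, where $v_\zeta$ is the weight valuation of a real cocharacter $\zeta$ of a torus of automorphisms.

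We also use three facts from [BJ1, BJ2].

- On measures of finite energy, $\beta=\int A+\nabla_K\|\cdot\|$ is the greatest lower semicontinuous extension, in the strong topology, of its restriction to divisorial measures.
- If $S(v)<\infty$, the largest psh function $\varphi_v$ with $\varphi_v(v)\le0$ satisfies $\mathrm{MA}(\varphi_v)=[v]$ and $\mathrm E(\varphi_v)=S(v)$.
- One has $\nabla_N\|\mathrm{MA}(\varphi)\|=\mathrm E^N(\varphi)-\nu\mathrm E(\varphi)$. The twisted energy $\mathrm E^N$ is increasing in $\varphi$, because $N$ is nef.

Thus $\Psi(v):=\nabla_{-K}\|[v]\|=(s-\nu)S(v)+\mathrm E^N(\varphi_v)$ for all such $v$. Psh functions are decreasing for the usual order on valuations, so $w\ge v$ implies $\varphi_w\ge\varphi_v$. Hence both terms of $\Psi$ are increasing in $v$.

Assume K-polystability. By the proof of (b) and the first fact, $\beta\ge0$ on all measures of finite energy. Let $\eta=\mathrm{MA}(\varphi)$ satisfy $\beta(\eta)=0$. We must show that $\eta=[v_\zeta]$ for some $\zeta$.

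*The measure is a Dirac mass.* Choose divisorial $\eta_k\to\eta$ strongly with $\beta(\eta_k)\to0$. By (8), $\int S\,d\eta_k-\|\eta_k\|\to0$. Lower semicontinuity of $S$ gives $\int S\,d\eta\le\|\eta\|$. By (4), $\eta=[v]$, and $A(v)=\Psi(v)<\infty$. The trivial valuation corresponds to $\zeta=0$, so after scaling we may assume $A(v)=1$.

*The valuation is quasi-monomial.* By [Xu, Theorem 1.1], the log canonical threshold of the graded sequence of valuation ideals of $v$ is computed by a quasi-monomial valuation $w$. After scaling, $w\ge v$ and $A(w)\le A(v)$. Since $\beta([w])\ge0$ and $s>\nu$, monotonicity forces $S(w)=S(v)$. Then $\mathrm E(\varphi_v)-\varphi_v(w)\ge S(w)$, and the variational principle gives $w=v$.

*Nearby valuations define products.* Choose a cone in which $v$ has positive, $\mathbb Q$-linearly independent coordinates. Being increasing and homogeneous, $\Psi$ is continuous in its interior. So $\kappa=1$, and Proposition 7 applies to rational points $v_i\to v$. The function $A_{X,D}$ is linear near $v$, nonnegative, and zero at $v$. Hence it vanishes near $v$. Every rational $w$ near $v$ is therefore dreamy with $\beta(w)=0$. By K-polystability, $w$ is induced, up to scaling, by a one-parameter subgroup of automorphisms.

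*These products come from one torus.* Fix $m$ such that $\mathcal R_m$ generates $\bigoplus_k\mathcal R_{km}$. The finitely many functions $w\mapsto w(f)$, for $0\ne f\in\mathcal R_m$, are linear with integer coefficients near $v$. Two of them that agree at $v$ therefore agree near $v$. So all $w$ near $v$ induce the same flag of subspaces of $\mathcal R_m$.

Let $P\subset\operatorname{Aut}(X,mL)$ be the stabiliser of this flag, and let $\mathbb T$ be a maximal torus of $P$. The one-parameter subgroup inducing a nearby rational $w$ lies in $P$, so it is conjugate in $P$ into $\mathbb T$. This conjugation preserves its filtration of $\mathcal R_m$, which generates its filtration of the whole ring. So it preserves $w$, and $w=v_{\zeta(w)}$ for a rational cocharacter $\zeta(w)$ of the image of $\mathbb T$ in $\operatorname{Aut}(X)$.

The cocharacter $\zeta(w)$ is read off from the values of $w$ on rational eigenfunctions. It therefore converges to some $\zeta$ as $w\to v$, and $v=v_\zeta$. ∎

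## 6. Proof of Theorem C

Put $\nu_0=n(\mu_0-s_0)$. We first find $t\in[1,n]$ with
$$\max\{\alpha_0(t+1),\delta_0t\}<s_0t+\nu_0.\tag{9}$$
If $\delta_0\ge2\alpha_0$ or $\nu_0\ge\alpha_0$, then $\Lambda=\max\{\delta_0,2\alpha_0\}$ and $t=1$ works. Otherwise take $t=\alpha_0/(\delta_0-\alpha_0)$. Then $\alpha_0(t+1)=\delta_0t$ and $\Lambda=\delta_0+\nu_0(1-1/t)$, so (9) is the hypothesis.

Let $X$ be the blow-up of $\mathbb P^n$ at a point, with hyperplane class $H$ and exceptional divisor $E$. For $L_0=H-eE$ with $e\in(0,1)$ rational, the invariants of $E$ are
$$T_0=1-e,\qquad S_0=\frac1{1-e^n}\int_e^1(1-u^n)\,du.$$
The ratio $S_0/(T_0-S_0)$ tends to $n$ as $e\to0$ and to $1$ as $e\to1$. By (9), we can choose $e$ and a rational $q$ with
$$\max\{\alpha_0T_0,\delta_0S_0\}<q<s_0S_0+\nu_0(T_0-S_0).$$
For small rational $\varepsilon>0$ put
$$L=\varepsilon L_0,\qquad N=\tfrac{\varepsilon\nu_0(1-e^n)}nH,\qquad P=-K_X-(1-\varepsilon q)E-s_0L-N.$$
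The class $P$ is ample, being close to $(n+1)H-nE$. Take a general $G\in|kP|$ with $k\ge2$ divisible, and set $\Delta=(1-\varepsilon q)E+G/k$.

This pair is log smooth and klt, and $-K\equiv s_0L+N$. Its slope is $\mu_0$. Its nef threshold is $s_0$, because $H$ is nef and trivial on $E$. Since $H\cdot(H-uE)^{n-1}=1$, we have $R(E)=T(E)$. Therefore
$$\beta(E)=\varepsilon\big(q-s_0S_0-\nu_0(T_0-S_0)\big)<0.$$
As $X$ is toric, $E$ is dreamy. So the pair is not K-semistable.

It remains to bound $\alpha$ and $\delta$. Write an effective $D\sim_{\mathbb Q}L_0$ as $\operatorname{ord}_E(D)E+D'$. Away from $E$, the divisor $D'$ has multiplicities at most one. Also $D'|_E$ has degree at most one. By inversion of adjunction, $(X,E+D')$ is lc. Thus every divisorial $v$ satisfies
$$v(D)\le\operatorname{ord}_E(D)\,v(E)+A_{X,E}(v).$$
Applying this to all $D$, and then to basis type divisors, gives
$$T(v)\le\varepsilon\big(T_0v(E)+A_{X,E}(v)\big),\qquad S(v)\le\varepsilon\big(S_0v(E)+A_{X,E}(v)\big).$$
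Since $(X,E+G)$ is lc, we also have $A(v)\ge\varepsilon q\,v(E)+\frac12A_{X,E}(v)$. Hence $\alpha\ge\alpha_0$ and $\delta\ge\delta_0$ once $\varepsilon\delta_0\le\frac12$. ∎

## 7. Proof of Theorem D

Put $E=E_8$, and let $E'\sim-2K-E$ be the $(-1)$-curve conjugate to $E$ under the Bertini involution. Then
$$L_\lambda=-K+(1-\lambda)E=(3-2\lambda)(-K)+(\lambda-1)E'.$$
After scaling and possibly exchanging $E$ and $E'$, it suffices to treat $L=-K+xE$ with $0\le x<1$.

Here $V=1+2x-x^2$ and $\mu=(1+x)/V$. Take $s=1/(1+3x)$. Then $N=sx(-K+E')$, which is nef. We have $\nu\le s$ exactly when $x\le x_0=(\sqrt{10}-1)/9$. In that range (ii) holds, and (i) follows from it by [HW, CM]. So Theorem B applies.

Assume now that $x>x_0$, and note that $x_0>0.24$. Put
$$b=\frac{s+\nu}2=\frac{1+6x+7x^2}{2V(1+3x)}\le\nu.$$
We have
$$7V^2(1+3x)-8(1+6x+7x^2)=(1-x)(42x^2+56x^3-21x^4-1)\ge0.$$
Hence $b\le7V/16\le7/8$. We claim that $bR(v)\le0.99$ for every divisorial $v$ with $A(v)=1$.

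*Suppose the centre of $v$ is not contained in $E$.* Contracting $E$ gives a smooth del Pezzo surface $Y$ of degree two, with $L=-K_Y-(1-x)E$ and $A_Y(v)=1$. We have $\delta(Y,-K_Y)\ge9/5$ [A+, Chapter 2]. Therefore
$$S(v)\le\frac2VS_{-K_Y}(v)\le\frac{10}{9V},\qquad bR(v)\le2bS(v)\le\frac{35}{36}.$$

*Suppose the centre of $v$ is contained in $E$.* Write an effective $D\sim_{\mathbb Q}L$ as $dE+D'$, where $E$ is not a component of $D'$. Then $D'\cdot E=1-x+d$. By inversion of adjunction, $(X,E+D'/(1-x+d))$ is lc near $E$. So
$$v(D)\le d\,v(E)+(1-x+d)(1-v(E))\le d+1-x.$$
Thus every $D$ with $v(D)\ge t$ contains $E$ with coefficient at least $t-(1-x)$.

Since $N\cdot E/N\cdot L=2/(1+2x)$, the normalised integrand defining $R(v)$ is at most
$$\min\Big\{1,\ 1-\frac{2(t-1+x)}{1+2x}\Big\}.$$
Hence $R(v)\le1-x+\frac{1+2x}4<1.13$, and $bR(v)<0.99$. This proves the claim.

It follows that $A\ge\frac\delta{100}S+bR$. Corollary 3 now gives $\beta(\eta)\ge\frac\delta{100}\|\eta\|$, so $(X,L)$ is divisorially stable. ∎
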